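\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=1.14in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sT}{{\mathcal T}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fP}{{\mathfrak P}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\disc}{\operatorname{disc}}

\title{Gamma products, large primes and the membership problem}
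\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

In \cite{NPSW}, Nosan, Pouly, Shirmohammadi and Worrell study the {\it membership problem} for hypergeometric sequences. One is given a recurrence $u_n=r(n)u_{n-1}$ with $r$ a rational function, an initial value and a number $\tau$, and one has to decide whether $u_n=\tau$ for some $n$. They give an algorithm when the zeros and poles of $r$ are rational, and leave the general case open. Further cases, among them quotients of monic polynomials which split over a quadratic field, are decided in \cite{KNSW}. Linear lower bounds for the Weil height of $u_n$ are proved in \cite{KKL}, again under restrictions on the zeros and poles. The difficulty is that $u_n$ may converge to a product of gamma values, and no method is known to test whether such a product equals $\tau$.

Here we solve the problem for all hypergeometric sequences of algebraic numbers. Theorem~\ref{main-thm} determines the order of growth of the height of $u_n$, with computable constants. In particular, the height has order $n\log n$ for all large $n$ as soon as the sequence has one irrational parameter (see Lemma~\ref{normal-form} for this notion). Decidability of the membership problem is Corollary~\ref{membership}. The proof depends on one deep and recent result, which we quote and do not reprove. This is the arithmetic Jacobian theorem behind OpenAI's proof of Vojta's conjecture \cite{OA1,OA2}, in the form used by Baccetti \cite{Bac} to decide the Skolem problem.

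The paper has four sections. Section~\ref{sec:gamma} puts a hypergeometric sequence in normal form and disposes of rational parameters. Section~\ref{sec:primes} shows that the values of an irreducible nonlinear polynomial at integers near $N$ often have a prime factor above $N^{1+c}$. Results of this kind are known, and we prove the effective version that we need. In Section~\ref{sec:heights} we give examples, state the main theorem and deduce the algorithm. Section~\ref{sec:proof} contains the new step. We show that these large primes rarely cancel between the numerator and the denominator of $u_N$, unless an affine relation between parameters forces them to, and this proves the main theorem.

\section{Gamma products}\label{sec:gamma}

Algebraic numbers are viewed inside $\C$, and are specified by a minimal polynomial and an isolating disc. Throughout the paper the constants implied by $O$, $\ll$ and $\asymp$ are computable from the data which have been fixed. The phrase ``for large $N$'' means ``for all $N$ beyond a computable bound''.

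\begin{defn}\label{hg-def}
A \emph{hypergeometric sequence} is a sequence of algebraic numbers satisfying $u_n=r(n)u_{n-1}$ for $n\ge1$, where $r\in\Qb(x)$ has no pole at a positive integer. It is specified by $r$ and $u_0$. We call it \emph{terminating} if $u_0=0$ or if $r$ vanishes at a positive integer.
\end{defn}

A terminating sequence is zero from a computable index on. The others have the following familiar normal form.

\begin{lem}\label{normal-form}
For a non-terminating hypergeometric sequence one can compute $\lambda\in\Qb^\times$, $Q\in\Qb(x)^\times$, algebraic numbers $\alpha_1,\ldots,\alpha_l$ $(l\ge0)$ and non-zero integers $m_1,\ldots,m_l$ such that for large $n$
\begin{equation}\label{nf}
u_n=Q(n)\,\lambda^n\,\Pi_n,\qquad
\Pi_n=\prod_{i=1}^l\prod_{b=1}^n(b-\alpha_i)^{m_i}
=\prod_{i=1}^l\left(\frac{\Gamma(n+1-\alpha_i)}{\Gamma(1-\alpha_i)}\right)^{m_i}.
\end{equation}
No $\alpha_i$ is a positive integer, and no two of them differ by an integer. We call the $\alpha_i$ the \emph{parameters} of the sequence.
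\end{lem}

\begin{proof}
In each coset of $\Z$ on which the total order of $r$ is non-zero, select a zero or pole $\alpha_i$ of $r$, and let $m_i$ be this total order. If $\alpha-\beta\in\Z$, then $(x-\alpha)/(x-\beta)$ has the form $Q(x)/Q(x-1)$. Hence
\[
r(x)=\lambda\,\frac{Q(x)}{Q(x-1)}\prod_{i=1}^l(x-\alpha_i)^{m_i}
\]
for suitable $\lambda$ and $Q$. The quotient $u_n/(Q(n)\lambda^n\Pi_n)$ is then constant for large $n$, and we absorb the constant into $Q$.
\end{proof}

Let $h$ be the absolute logarithmic Weil height. For a non-zero element $x$ of a number field $E$, the product formula gives
\begin{equation}\label{height}
2\,[E:\Q]\,h(x)=\sum_{\iota:E\to\C}\bigl|\log|\iota x|\bigr|+\sum_{\fP}|\ord_\fP x|\,\log \mathrm{N}\fP .
\end{equation}
From \eqref{nf} we have
\begin{equation}\label{trivial}
h(u_n)=h(\lambda^n\Pi_n)+O(\log n)\ll n\log n .
\end{equation}
We shall use the prime ideal theorem for a fixed ray class of a fixed number field, with error term $O(x/\log^2x)$. Its constants are computable by \cite{LO,St}.

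When the parameters are rational, primes of size about $n$ suffice. The next argument is of the same kind as the one in \cite{NPSW}.

\begin{prop}\label{rational-case}
Suppose that $l\ge1$, that all parameters are rational and that $\sum m_i=0$. Then $h(u_n)\asymp n$ for large $n$.
\end{prop}

\begin{proof}
Write $\alpha_i=-c_i/D$ with integers $c_i$ and $D\ge1$. Then $\Pi_n=\prod_{i,b}(Db+c_i)^{m_i}$. If $p\nmid D$, then for each $i$ a power $p^j$ divides $n/p^j+O(1)$ of the numbers $Db+c_i$. Thus $\ord_p(\Pi_n)\log p=O(\log n)$, and it vanishes unless $p\ll n$. The primes dividing $D$ contribute $O(n)$ to \eqref{height}, and $\log|\Pi_n|=O(\log n)$. This gives $h(u_n)\ll n$.

The $c_i$ are distinct modulo $D$. Let $a\in[1,D]$ be the smallest of their least positive residues. Consider a prime $p\equiv1\pmod D$ with
\[
\frac{Dn}{a+2/3}<p<\frac{Dn}{a+1/3}.
\]
For large $n$, exactly one of the numbers $Db+c_i$ with $1\le b\le n$ and $1\le i\le l$ is a multiple of $p$, namely $ap$. So $\ord_p\Pi_n\ne0$, while $\lambda$ is a unit above $p$. There are $\gg n/\log n$ such primes, and \eqref{height} gives $h(u_n)\gg n$.
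\end{proof}

\section{Exponential sums and existence of large primes}\label{sec:primes}

In this section $\alpha$ is an irrational algebraic number of degree $d$. Let $f\in\Z[x]$ be its primitive minimal polynomial, with leading coefficient $f_0>0$, and let $\sO$ be the ring of integers of $K=\Q(\alpha)$. We fix a rational number $0<\eta\le1/2$ and put
\[
I_N=\{n\in\Z:\ (1-\eta)N<n\le N\}.
\]

\begin{prop}\label{large-primes}
One can compute rational numbers $c,\delta\in(0,1)$ such that, for large $N$, there are at least $\delta N$ integers $n\in I_N$ for which $f(n)$ has a prime factor greater than $N^{1+c}$.
\end{prop}

Results of this type were proved by Heath-Brown \cite{HB} for $x^3+2$, by Ermoshin \cite{Er} for monic cubics, and by Hu and by Lee in arbitrary degree (see \cite{Lee} and the references there). We include a proof because we need arbitrary $\eta$ and computable constants. Its ingredients are Chebyshev's identity, a parametrization of roots of congruences, repeated differencing and Weil's bound, as in \cite{HB,Lee}, and we claim no novelty for them.

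Write $e(x)=e^{2\pi ix}$ and $e_m(x)=e(x/m)$. Fractions inside $e_m$ are computed modulo $m$. The following is a simple form of the $q$-analogue of van der Corput's method.

\begin{lem}\label{vdc}
Let $p$ be a prime, and let $\varphi\in\F_p(t)$ be non-zero, of degree at most $D$, and vanishing at infinity. Let $\psi_0,\ldots,\psi_s$ be functions on $\Z$ of absolute value $1$. Assume that $\psi_0$ has period $p$ and equals $e_p(\varphi(t))$ outside at most $D$ residue classes. Assume that each $\psi_i$ with $i\ge1$ has a period which is prime to $p$ and at most $p^2$. If $T\ge p^3$ and $I$ is an interval of at most $T$ integers, then
\[
\sum_{t\in I}\psi_0(t)\cdots\psi_s(t)\ll_{D,s}T\,p^{-2^{-s-1}}.
\]
\end{lem}

\begin{proof}
We may assume $p>D$, and we use induction on $s$. By Weil's bound (see \cite{Bo}), the sum of $\psi_0$ over a period is $O_D(p^{1/2})$. For $s=0$ our sum is therefore $\ll Tp^{-1/2}+p$, as required.

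Let $s\ge1$, let $a$ be the given period of $\psi_s$, and put $U=\lfloor p^{1/2}\rfloor$. Let $z(t)$ be the summand, extended by zero outside $I$. We have $U\sum_tz(t)=\sum_t\sum_{u=1}^Uz(t+ua)$, and at most $2T$ values of $t$ contribute on the right. Cauchy's inequality gives
\[
\Bigl|\frac1T\sum_tz(t)\Bigr|^2\le\frac2U+\frac4U\sum_{u=1}^{U-1}\Bigl|\frac1T\sum_tz(t+ua)\overline{z(t)}\Bigr|.
\]
In the inner sums $\psi_s$ has disappeared, and $\varphi$ is replaced by $\varphi(t+ua)-\varphi(t)$. This function is non-zero. Indeed $p\nmid ua$, so otherwise $\varphi$ would have at least $p$ poles. The induction hypothesis, with $2D$ in place of $D$, bounds the right-hand side by $O(p^{-2^{-s}})$.
\end{proof}

\begin{lem}\label{smooth-divisor}
There is a computable $\sigma>0$ such that, for large $N$, there are $\gg N$ integers $n\in I_N$ for which $f(n)$ has a divisor greater than $N^{1+\sigma}$ with all prime factors at most $N$.
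\end{lem}

\begin{proof}
{\it Step 1: the moduli.} Put
\[
k=8d^3+2,\qquad \kappa=2^{-2k-1},\qquad \sigma=\frac{\kappa}{5(k+8d)},
\]
\[
P=N^{1/(k+8d)},\qquad L=P^{8d},\qquad T=\lfloor P^4\rfloor .
\]
Thus $N=P^kL$, $L^{d^2}=P^{k-2}$ and $P^\kappa=N^{5\sigma}$.

Let $\sM$ be the set of products $\fm$ of $k$ prime ideals of $\sO$ of degree one, lying over distinct primes in $(P^{1+\sigma},P^{1+2\sigma}]$. We write $m$ for the norm of $\fm$. Consider also the prime ideals of degree one with norm $\ell\in(L^{1+\sigma},L^{1+2\sigma}]$ which have a totally positive generator. By the unit theorem we may choose for each of them such a generator $\gamma$, all of whose conjugates have absolute value $\asymp\ell^{1/d}$. Let $\sG$ be the set of these generators. The prime ideal theorem gives
\begin{equation}\label{mass}
\sum_{\fm\in\sM}\frac1m\asymp1,\qquad\sum_{\gamma\in\sG}\frac1\ell\asymp1 .
\end{equation}
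Each product $m\ell$ is squarefree, lies in $(N^{1+\sigma},N^{1+2\sigma}]$, and has all its prime factors between $P$ and $N$. For large $N$ it is prime to $f_0$. There are then integers $\nu_\fm$ and $\nu_{\fm\gamma}$ congruent to $\alpha$ modulo $\fm$ and $\fm\gamma$ respectively, and $m\ell$ divides $f(n)$ whenever $n\equiv\nu_{\fm\gamma}\pmod{m\ell}$.

Let $W(x)=(1-x)^4(x-1+\eta)^4$ on $[1-\eta,1]$ and $W(x)=0$ elsewhere. Put
\[
X=\sum_{\fm,\gamma}\ \sum_{n\equiv\nu_{\fm\gamma}\ (m\ell)}W(n/N).
\]
Since $f(n)$ has $O(1)$ prime factors above $P$, each $n$ is counted $O(1)$ times. So it is enough to show that $X\gg N$. By Poisson summation,
\[
X=\sum_{j\in\Z}X_j,\qquad
X_j=\sum_{\fm,\gamma}\frac N{m\ell}\,\widehat W\Bigl(\frac{jN}{m\ell}\Bigr)\,e\Bigl(\frac{j\nu_{\fm\gamma}}{m\ell}\Bigr).
\]
We have $X_0\gg N$ by \eqref{mass}. Both $\widehat W(y)$ and its derivative are $O((1+|y|)^{-4})$, so the terms with $|j|>N^{3\sigma}$ contribute $O(N^{1-\sigma})$. It remains to prove that
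\begin{equation}\label{goal}
X_j\ll N^{1-4\sigma}\qquad\text{for }0<|j|\le N^{3\sigma}.
\end{equation}
Note that $|j|<P$ in this range.

{\it Step 2: the roots along a block.} Partition $\sO$ into blocks $\{\gamma_0+1,\ldots,\gamma_0+T\}$. The conjugates of the elements of a block meeting $\sG$ are $O(L^{(1+2\sigma)/d})$, so there are $O(L^{1+2\sigma}/T)$ such blocks. Fix one of them, and put $F(t)=\mathrm N_{K/\Q}(t+\gamma_0)$.

An element of prime norm generates $K$, and hence so does $\gamma_0$. We have $f_0\alpha\in\sO$ and $\disc(F)\,\sO\subset\Z[\gamma_0]$. Therefore
\[
q\alpha=B(-\gamma_0),\qquad q=f_0|\disc F|,\quad B\in\Z[t],\quad 1\le\deg B<d .
\]
The conjugates of $\gamma_0$ have absolute value at most $L$. By Lagrange interpolation at the roots of $F$, the coefficients of $B$ and the values $B(1),\ldots,B(T)$ are $O(L^{d(d-1)})$, and so is $q$. For large $N$ all of them are at most $P^{k-2}$ in absolute value.

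For this block we discard those $\fm$ for which $m$ has a common factor with $q$ or with the leading coefficient of $B$. Only $O(1)$ primes above $P$ are involved, so the discarded ideals have $\sum1/m\ll1/P$. Over all blocks this changes $X_j$ by $O(N/P)$.

Let $\gamma=\gamma_0+t\in\sG$, so that $\ell=F(t)$. Let $\rho\in[0,\ell)$ be the integer congruent to $\alpha$ modulo $\gamma$. Since $t\equiv-\gamma_0\pmod\gamma$, we have
\[
q\rho=B(t)+\ell\,w(t),\qquad w(t)\in\Z,\quad |w(t)|\le2P^{k-2}.
\]
Write $\nu_{\fm\gamma}=\rho+\ell y$. Reducing modulo $m$, we get
\[
y\equiv\frac{q\nu_\fm-B(t)}{qF(t)}-\frac{w(t)}q\pmod m .
\]
Let $\bar q$ be an inverse of $q$ modulo $m$, and $\bar m$ an inverse of $m$ modulo $q$. Then $\bar q/m+\bar m/q\equiv1/(mq)\pmod1$. As $m>P^k$ and $|j|<P$, it follows that
\begin{equation}\label{phase}
e\Bigl(\frac{j\nu_{\fm\gamma}}{m\ell}\Bigr)=e_q\bigl(j\bar m\,w(t)\bigr)\,\chi_\fm(t)+O(1/P),\qquad
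\chi_\fm(t)=e_m\Bigl(j\,\frac{q\nu_\fm-B(t)}{qF(t)}\Bigr).
\end{equation}
By the Chinese remainder theorem, $\chi_\fm(t)=\prod_{p\mid m}e_p(\varphi_p(t))$. Each $\varphi_p\in\F_p(t)$ is non-zero, has degree at most $d$ and vanishes at infinity. We extend $\chi_\fm$ to all integers $t$ by giving each factor the value $1$ where $p\mid F(t)$.

If $m\ne m'$, some prime divides $m$ and not $m'$. Applying Lemma~\ref{vdc} to this prime, with $s=2k-1$, we obtain
\begin{equation}\label{correlation}
\sum_{t=1}^T\chi_\fm(t)\overline{\chi_{\fm'}(t)}\ll TP^{-2\kappa}\qquad(m\ne m').
\end{equation}

{\it Step 3: Cauchy's inequality.} Let $\ell_0$ be the norm of one element of $\sG$ in the block. The conjugates of this element are $\gg P^8$, so $\ell=\ell_0(1+O(P^{-4}))$ throughout the block. We may therefore replace $\ell$ by $\ell_0$ in the weight $\frac N{m\ell}\widehat W(\frac{jN}{m\ell})$ and drop the error term of \eqref{phase}. The total cost over all blocks is $O(N/P)$. The block then contributes $NS/\ell_0$, where
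\[
S=\sum_\fm\frac{a_\fm}m\sum_{\substack{1\le t\le T\\ \gamma_0+t\in\sG}}e_q\bigl(j\bar m\,w(t)\bigr)\chi_\fm(t),\qquad a_\fm=\widehat W\Bigl(\frac{jN}{m\ell_0}\Bigr)\ll1 .
\]
Let $S_b$ be the part of $S$ with $m\equiv b\pmod q$, and let $\mu_b=\sum1/m$ over the same ideals. In $S_b$ the factor $e_q(j\bar m\,w(t))$ does not depend on $\fm$, so Cauchy's inequality in $t$ removes it. There are $O(1)$ ideals in $\sM$ of any given norm, and \eqref{correlation} gives
\[
|S_b|^2\le T\sum_{t=1}^T\Bigl|\sum_{m\equiv b\ (q)}\frac{a_\fm}m\chi_\fm(t)\Bigr|^2
\ll T^2\bigl(P^{-2\kappa}\mu_b^2+P^{-k}\mu_b\bigr).
\]
We have $\sum_b\mu_b\ll1$, and so $\sum_b\mu_b^{1/2}\ll q^{1/2}\le P^{k/2-1}$. Hence $S\ll TP^{-\kappa}$. Summing over the blocks, we find
\[
X_j\ll\frac NP+\frac{L^{1+2\sigma}}T\cdot\frac N{L^{1+\sigma}}\cdot TP^{-\kappa}\ll N^{1+\sigma}P^{-\kappa}=N^{1-4\sigma},
\]
which is \eqref{goal}.
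\end{proof}

\begin{proof}[Proof of Proposition~\ref{large-primes}]
Let $f_+(n)$ be the largest divisor of $f(n)$ composed of primes greater than $N$. The number of roots of $f$ modulo a prime power is bounded, by Hensel's lemma. The prime ideal theorem then gives
\[
\sum_{n\in I_N}\sum_{p\le N}\ord_p(f(n))\log p=|I_N|\log N+O(N).
\]
Since $\log|f(n)|=d\log N+O(1)$ on $I_N$, we obtain Chebyshev's identity
\begin{equation}\label{cheb}
\sum_{n\in I_N}\log f_+(n)=(d-1)|I_N|\log N+O(N).
\end{equation}

Count the prime factors of $f_+(n)$ with multiplicity. If there are at least $d$ of them, the smallest is $O(N)$. A prime above $N$ divides $f(n)$ for at most $d$ values $n\in I_N$, so this happens for $O(N/\log N)$ values of $n$. On the other hand, Lemma~\ref{smooth-divisor} provides a rational $\delta_0\in(0,1)$ and at least $\delta_0N$ values of $n$ with $f_+(n)\ll N^{d-1-\sigma}$. For these, $f_+(n)$ has at most $d-2$ prime factors.

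Put $c=\delta=\delta_0/(3d)$, and let $Y$ be the number of $n\in I_N$ for which $f(n)$ has a prime factor above $N^{1+c}$. The left-hand side of \eqref{cheb} is at most
\[
(1+c)\bigl((d-1)|I_N|-\delta_0N\bigr)\log N+dY\log N+O(N).
\]
Hence $dY\ge(\delta_0-cd)N-O(N/\log N)$, and $Y\ge\delta N$ for large $N$.
\end{proof}

\section{Heights and the membership problem}\label{sec:heights}

Proposition~\ref{large-primes} supplies many large primes dividing individual factors of the product $\Pi_N$ in \eqref{nf}. It does not say that any of them survives in $\Pi_N$. The following two examples show why we need such primes and how they can be lost.

\begin{ex}[a cubic gamma product]\label{cubic-example}
Let $\theta_1,\theta_2,\theta_3$ be the roots of $x^3-3x+1$, and put
\[
u_n=\prod_{b=1}^n\frac{b^3-3b+1}{b^3-3b-1},\qquad\text{so that}\qquad
\lim_{n\to\infty}u_n=\prod_{i=1}^3\frac{\Gamma(1+\theta_i)}{\Gamma(1-\theta_i)}.
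\]
Numerical approximation bounds the solutions of $u_n=\tau$ once $\tau$ has been separated from the limit, but it gives no way of knowing that this will happen. The two cubics have the same number of roots modulo every prime power, so $\ord_pu_n=O(\log n)$ for each $p$. Thus any fixed finite set of places contributes only $O(\log n)$ to the height.
\end{ex}

\begin{ex}[forced cancellation]\label{affine-example}
The sequence $u_N=\prod_{b=1}^N(b^2+\frac14)/(b^2+1)$ has parameters $\pm i/2$ and $\pm i$. A prime dividing $4a^2+1$ also divides $b^2+1$ for $b=2a$. So the large primes which enter the numerator at indices $a\le N/2$ are matched in the denominator. For $a>N/2$ the index $2a$ is out of range.
\end{ex}

We shall see that the mechanism of Example~\ref{affine-example} is the only one that affects a positive proportion of the indices. This leads to our main result.

\begin{thm}\label{main-thm}
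Let $(u_n)$ be a non-terminating hypergeometric sequence, written in the form \eqref{nf}. The following hold for all large $n$.
\begin{itemize}
\item[(i)] If some parameter is irrational, or if $\sum m_i\ne0$, then $h(u_n)\asymp n\log n$.
\item[(ii)] Suppose that all parameters are rational and $\sum m_i=0$. If $l\ge1$, or if $\lambda$ is not a root of unity, then $h(u_n)\asymp n$.
\item[(iii)] In the remaining case $u_n=\lambda^nQ(n)$ and $\lambda$ is a root of unity.
\end{itemize}
The implied constants, and the index from which these statements hold, are computable from $r$ and $u_0$.
\end{thm}

The proof occupies Section~\ref{sec:proof}.

\begin{cor}\label{membership}
There is an algorithm which takes a hypergeometric sequence $(u_n)$ and an algebraic number $\tau$, and computes $\{n:u_n=\tau\}$ as the union of a finite set and finitely many arithmetic progressions. In particular, the membership problem for hypergeometric sequences is decidable.
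\end{cor}

\begin{proof}
This is clear for terminating sequences. Otherwise compute the normal form \eqref{nf} and determine which case of Theorem~\ref{main-thm} applies. In cases (i) and (ii) the theorem gives an index beyond which $h(u_n)>h(\tau)$. In case (iii), $\lambda^n$ is constant on each residue class modulo the order of $\lambda$. For large $n$ in such a class, the equation $u_n=\tau$ becomes a polynomial equation in $n$. It either holds identically or has a computable finite set of solutions. In all cases the finitely many remaining indices are tested directly.
\end{proof}

\begin{remark}
The algorithm never compares $\tau$ with the limit of the sequence, and it does not decide whether they are equal. We claim no complexity bound, since the constants in Theorem~\ref{jacobian} below come from an unbounded search.
\end{remark}

\section{Proof of the height estimates}\label{sec:proof}

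We first describe the Diophantine input. Let $z=(z_1,\ldots,z_s)$ be coordinates. By a {\it frame} we mean a tuple $\phi=(\phi_1,\ldots,\phi_s)$ of algebraically independent elements of $\Q(z)$. Its logarithmic Jacobian is the non-zero rational function
\[
\Jac_\phi=\frac1{\phi_1\cdots\phi_s}\det\Bigl(\frac{\partial\phi_i}{\partial z_j}\Bigr).
\]
Let $\sF$ be a finite non-empty set of frames. Let $z\in\Q^s$ be a point at which all the $\phi_i$ and $\Jac_\phi$, for $\phi\in\sF$, are defined and non-zero. For a place $v$ of $\Q$, put $\pi_\phi(z,v)=\log p$ if $v$ is a prime $p$ at which some $\phi_i(z)$ is not a unit. Put $\pi_\phi(z,v)=0$ otherwise, in particular for $v=\infty$. With the usual absolute values, define
\[
G_v(z)=\max_{\phi\in\sF}\bigl(\log|\Jac_\phi(z)|_v-\pi_\phi(z,v)\bigr),\qquad G(z)=\sum_vG_v(z).
\]

\begin{thm}[OpenAI \cite{OA1,OA2}]\label{jacobian}
Given $\sF$, one can compute a non-zero polynomial $\Phi\in\Z[z_1,\ldots,z_s]$ with the following property. If $z\in\Q^s$ and $\Phi(z)\ne0$, then $G(z)$ is defined and
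\[
G(z)\le\max_jh(z_j).
\]
\end{thm}

This is an effective special case of the arithmetic Jacobian theorem. We take that theorem from \cite[\S2.1]{Bac}, where it is stated in model-theoretic form. For the number field $\Q$ and a purely transcendental subfield $\Q(z)$ of the model, with basis of differentials $dz_1,\ldots,dz_s$, it reads as follows.

\begin{quote}
There is a fixed finite set $\sT$ of first-order sentences, true of $\Q$ with its places and heights, which has the following property. In any countably saturated model of $\sT$, let $H$ be a real number exceeding every standard integer. Let $z_1,\ldots,z_s$ be field elements of height at most $H$ which are algebraically independent over the prime field. Then $nG(z)\le H$ for every standard integer $n\ge1$.
\end{quote}

Theorem~\ref{jacobian} follows by the proof search of \cite{OA2} and \cite[\S2.4]{Bac}, which we recall. Adjoin constants $z_1,\ldots,z_s,H$. Add to $\sT$ the sentences $H=\max_jh(z_j)$ and $G(z)>H$, the sentence $H>n$ for every $n$, and the sentence $\Psi(z)\ne0$ for every non-zero $\Psi\in\Z[z]$. This computable theory has no countably saturated model, so it is inconsistent. By enumerating proofs we find a finite inconsistent part of it. Let $n_0$ bound the integers $n$ occurring there. Take for $\Phi$ the product of the polynomials $\Psi$ which occur, the numerators and denominators of all $\phi_i$ and $\Jac_\phi$, and a non-zero polynomial vanishing at the finitely many rational points with $\max_jh(z_j)\le n_0$.

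Inequalities of Vojta's type bound greatest common divisors, as explained by Silverman \cite{Si}. We need the following instance.

\begin{lem}\label{gcd}
Let $f,g\in\Z[x]$ be non-constant and let $k\ge1$. One can compute a non-zero $\Phi\in\Z[x_0,x_1,y_1,\ldots,x_k,y_k]$ with the following property. Let $z=(x_0,x_1,y_1,\ldots,x_k,y_k)$ be a tuple of integers in $[1,N]$ with $\Phi(z)\ne0$. Let $p_1,\ldots,p_k$ be distinct primes such that
\[
p_i\mid f(x_0+x_i),\qquad p_i\mid g(y_i),\qquad p_i\nmid f'(x_0+x_i)\,g'(y_i).
\]
Then $p_1\cdots p_k\le N\,x_0\prod_{i=1}^kx_iy_i$.
\end{lem}

\begin{proof}
We use $2k+1$ basic frames. The first is the coordinate frame. For each $i\ge1$, a second one is obtained from it by replacing $x_i$ with $f(x_0+x_i)/g(y_i)$, and a third by replacing $y_i$ with $g(y_i)/f(x_0+x_i)$. Their ordinary Jacobian determinants are
\[
1,\qquad\frac{f'(x_0+x_i)}{g(y_i)},\qquad\frac{g'(y_i)}{f(x_0+x_i)} .
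\]
Let $\sF$ consist of all translates of the basic frames by vectors in $\{0,1\}^{2k+1}$, and let $\Phi$ be given by Theorem~\ref{jacobian}.

Suppose that a basic frame has $p$-integral values at $z$. Then one of its translates $\phi$ has values which are all $p$-adic units. For this translate $\pi_\phi(z,p)=0$, and $|\Jac_\phi(z)|_p$ is the $p$-adic absolute value of the ordinary Jacobian. The coordinate frame thus gives $G_p(z)\ge0$ for all $p$. At $p=p_i$, one of the two reciprocal quotients is integral, and the corresponding frame gives $G_{p_i}(z)\ge\log p_i$. Finally, the coordinate frame gives $G_\infty(z)\ge-\log(x_0\prod x_iy_i)$. The lemma follows from $G(z)\le\log N$.
\end{proof}

We can now bound the cancellation which is not forced. Let $\alpha,\beta$ be elements of a number field $E$, with $\alpha$ irrational, and let $c\in(0,1)$ be rational. We say that an integer $a\in(N/2,N]$ is {\it accidental} for $(\alpha,\beta)$ if there are an integer $b\in[1,N]$ and a prime ideal $\fP$ of $E$, lying over a prime $p>N^{1+c}$, such that
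\begin{equation}\label{accident}
\ord_\fP(a-\alpha)>0,\qquad\ord_\fP(b-\beta)>0,\qquad\frac{b-\beta}{a-\alpha}\notin\Q .
\end{equation}

\begin{prop}\label{few-accidents}
Let $\varepsilon>0$ be rational. For large $N$, at most $\varepsilon N$ integers are accidental for $(\alpha,\beta)$.
\end{prop}

Lemma~\ref{gcd} with $k=1$ does not prevent a single accident. The idea is to apply it to many accidents in one short interval, so that they share the variable $x_0$. Granville \cite{Gr} uses neighbouring arguments in a similar way to count squarefree values by means of the $abc$ inequality. The main work is to keep our points off the hypersurface $\Phi=0$.

Let $f$ and $g$ be the primitive minimal polynomials of $\alpha$ and $\beta$, and let $d=\deg f$. For each accidental $a$ fix a choice $b_a,\fP_a,p_a$ as in \eqref{accident}. For large $N$ the prime $p_a$ divides neither the leading coefficients nor the discriminants of $f$ and $g$. Then $\alpha$ and $\beta$ are integral at $\fP_a$, and
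\begin{equation}\label{divides}
p_a\mid f(a),\qquad p_a\mid g(b_a),\qquad p_a\nmid f'(a)\,g'(b_a).
\end{equation}
Since $p_a>N$, each prime occurs as $p_a$ for at most $d$ values of $a$. Put $J=\lceil N^{c/2}\rceil$. The proof of the next lemma begins with D\"orge's argument by divided differences \cite{Do}, with the derivatives controlled as in \cite{BP}.

\begin{lem}\label{curves}
Fix $D\ge1$ and a rational $\varepsilon>0$. For large $N$ the following holds. If $V$ is an interval of length $J$ and $C\in\Q[x,y]$ is non-zero of degree at most $D$, then $C(a,b_a)=0$ for fewer than $\varepsilon J$ accidental integers $a\in V$.
\end{lem}

\begin{proof}
Suppose not. The constants below do not depend on $V$ or on the coefficients of $C$. Passing to a factor, we may assume that $C$ is irreducible and vanishes at $\gg J$ of the points $(a,b_a)$ with $a\in V$. These points have distinct abscissae, so $C$ involves $y$. Fix an integer $\nu$ with $(\nu-1)c\ge2$. Then $J^{\nu-1}\ge N$.

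Away from $O(1)$ abscissae, the real curve $C=0$ over $V$ is a union of $O(1)$ graphs of analytic functions $\varphi$ on intervals. We subdivide these graphs so that on each piece each of the inequalities
\begin{equation}\label{derivatives}
|\varphi|\le N,\qquad|\varphi^{(i)}|\le NJ^{1/2-i}\quad(1\le i\le\nu)
\end{equation}
holds either everywhere or nowhere. These are semialgebraic conditions of bounded complexity, so there are $O(1)$ pieces.

Our points lie on pieces where $|\varphi|\le N$. Suppose that the inequality for $\varphi^{(i)}$ fails on such a piece, lying over an interval of length $\Delta>0$. The mean value theorem for the $i$th finite difference with step $\Delta/(i+1)$ gives
\[
\Bigl(\frac\Delta{i+1}\Bigr)^iNJ^{1/2-i}\le2^iN .
\]
Hence $\Delta\ll J^{1-1/(2\nu)}$, and these pieces carry $O(J^{1-1/(2\nu)})$ points in total. So some piece satisfying all of \eqref{derivatives} carries $\gg J$ points. Among them we can find $\nu D+1$ points whose abscissae lie in an interval of length $O(1)$. Let $a^*$ be one of these abscissae.

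The divided difference of $\varphi$ at any $\nu+1$ of these points is a rational number with denominator $O(1)$. It equals $\varphi^{(\nu)}(\xi)/\nu!$ for some $\xi$, which is $O(J^{-1/2})$. For large $N$ it is therefore zero. So all $\nu D+1$ points lie on the graph of a polynomial $R\in\Q[x]$ of degree less than $\nu$. By Lagrange interpolation, the coefficients of $R$ have a common denominator $O(1)$. The polynomial $C(x,R(x))$ has degree at most $\nu D$ and has $\nu D+1$ zeros, so it vanishes identically. Hence $C$ is a constant multiple of $y-R(x)$, and $\varphi=R$.

For each of the $\gg J$ points on the curve we now have
\[
R(\alpha)-\beta\equiv R(a)-b_a=0\pmod{\fP_a}.
\]
The number $R(\alpha)-\beta$ has bounded denominator. Its conjugates are $O(N^\nu)$, by \eqref{derivatives} and the expansion
\begin{equation}\label{taylor}
R(\alpha)=\sum_{i=0}^{\deg R}\frac{R^{(i)}(a^*)}{i!}(\alpha-a^*)^i .
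\end{equation}
If it were non-zero, only $O(1)$ prime ideals of norm above $N$ could divide it. Thus $R(\alpha)=\beta$.

Suppose that $\mu=\deg R\ge2$. The leading coefficient of $R$ is $\gg1$ in absolute value and $a^*>N/2$, so the last term of \eqref{taylor} is $\gg N^\mu$ in absolute value. By \eqref{derivatives}, the other terms are $O(N+N^\mu J^{-1/2})$. This contradicts $R(\alpha)=\beta$ for large $N$. So $\deg R\le1$. But then
\[
\frac{b_{a^*}-\beta}{a^*-\alpha}=\frac{R(a^*)-R(\alpha)}{a^*-\alpha}\in\Q,
\]
contrary to \eqref{accident}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{few-accidents}]
Fix an integer $k>4/c$. Let $\Phi$ be the polynomial of Lemma~\ref{gcd} for $f,g,k$, and let $D\ge1$ bound its degree. Suppose that $N$ is large and that more than $\varepsilon N$ integers are accidental. We can cover $(N/2,N]$ by at most $N/J$ intervals $(x_0,x_0+J]$ with integers $\lfloor N/2\rfloor\le x_0<N$. One of them, say $V$, contains at least $\varepsilon J$ accidental integers. Since $x_0$ is large, $\Phi$ remains a non-zero polynomial after we substitute this value for its first variable.

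We now choose accidental integers $a_1,\ldots,a_k\in V$ one at a time, substituting $x_i=a_i-x_0$ and $y_i=b_{a_i}$ at the $i$th step. We require that the primes $p_{a_i}$ be distinct and that the polynomial stay non-zero. Before the $i$th step, view it as a polynomial in the later variables with coefficients in $\Q[x_i,y_i]$, and pick a non-zero coefficient. By Lemma~\ref{curves}, applied with $\varepsilon/2$, this coefficient vanishes at $(a-x_0,b_a)$ for fewer than $\varepsilon J/2$ accidental $a\in V$. At most $dk$ further values of $a$ repeat an earlier prime. So a choice is possible.

We arrive at a point where $\Phi\ne0$. By \eqref{divides} and Lemma~\ref{gcd},
\[
N^{k(1+c)}<p_{a_1}\cdots p_{a_k}\le N^2(JN)^k\le2^kN^{2+k(1+c/2)} .
\]
Since $kc/2>2$, this is false for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-thm}]
Part (iii) is \eqref{nf}. If $l\ge1$, part (ii) is Proposition~\ref{rational-case}. If $l=0$, it follows from $h(u_n)=nh(\lambda)+O(\log n)$ and Kronecker's theorem. The upper bound in (i) is \eqref{trivial}. If $\sum m_i\ne0$, then $\log|u_n|=(\sum m_i)\,n\log n+O(n)$ by Stirling's formula, and \eqref{height} gives the lower bound.

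Suppose finally that some parameter $\theta$ is irrational. Among the parameters of the form $s\theta+t$ with $s\in\Q^\times$ and $t\in\Q$, choose one with $|s|$ minimal. We number the parameters so that this is $\alpha=\alpha_1$. Then every parameter in $\Q^\times\alpha+\Q$ can be written uniquely as
\[
\alpha_i=s_i\alpha+t_i,\qquad s_i,t_i\in\Q,\quad|s_i|\ge1 .
\]
Choose a rational $0<\eta\le1/2$ such that $(1-\eta)s_i>1$ whenever $s_i>1$.

Let $N$ be large, $a\in I_N$ and $1\le b\le N$. We claim that
\begin{equation}\label{no-forced}
\frac{b-\alpha_i}{a-\alpha}\in\Q\quad\text{only if}\quad i=1\ \text{ and }\ b=a .
\end{equation}
The quotient is non-zero, because $\alpha_i$ is not a positive integer. If it is rational, then $\alpha_i\in\Q^\times\alpha+\Q$, the quotient equals $s_i$, and $b=s_ia+t_i$. If $s_i\le-1$ this gives $b<0$, and if $s_i>1$ it gives $b>N$. So $s_i=1$ and $\alpha_i-\alpha=b-a\in\Z$. By Lemma~\ref{normal-form} we have $i=1$ and $b=a$, as claimed.

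Let $c,\delta$ be given by Proposition~\ref{large-primes} for $\alpha$ and $\eta$, and let $E=\Q(\lambda,\alpha_1,\ldots,\alpha_l)$. Apply Proposition~\ref{few-accidents} to each pair $(\alpha,\alpha_i)$ with $\varepsilon=\delta/(2l)$. We obtain at least $\delta N/2$ integers $a\in I_N$ which are accidental for none of these pairs, and for which some prime ideal $\fP$ of $E$, lying over a prime $p>N^{1+c}$, has $\ord_\fP(a-\alpha)>0$.

For large $N$, all the $\alpha_i$ are integral at such a $\fP$, and $\lambda$ is a unit there. By \eqref{accident} and \eqref{no-forced}, the only factor $b-\alpha_i$ of $\Pi_N$ divisible by $\fP$ is $a-\alpha_1$. Therefore
\[
\ord_\fP(\lambda^N\Pi_N)=m_1\ord_\fP(a-\alpha)\ne0 .
\]
Different integers $a$ give different ideals $\fP$, since $p>N$. So \eqref{height} yields
\[
h(\lambda^N\Pi_N)\ge\frac{\delta}{4\,[E:\Q]}\,N\log N ,
\]
and \eqref{trivial} gives $h(u_N)\gg N\log N$. All constants and thresholds used above are computable, so the theorem is proved.
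\end{proof}

\end{document}
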